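\documentclass{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\ev}{ev}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\one}{\mathbf 1}
\newcommand{\MM}{\overline{\mathcal M}}
\newcommand{\MU}{\underline{\mathcal M}}
\newcommand{\gh}{\widehat{\mathfrak g}}

\begin{document}

\title[Cohomological Field Theories of Calabi-Yau Categories]{Blown-Up Moduli Spaces and Cohomological Field Theories of Calabi-Yau Categories}
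\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a Topological Conformal Field Theory (TCFT) with positive boundary, equipped with a splitting of its Hodge filtration, extends over the Deligne-Mumford spaces in all genera. Hence the Hochschild homology of a smooth proper Calabi-Yau category with a splitting carries a Cohomological Field Theory (CohFT), as predicted by Kontsevich. The theory has a flat unit when the splitting is compatible with the trace. Using the Quantum Master Equation (QME) for the fundamental chains of the blown-up moduli spaces, we prove that its correlators are the categorical enumerative invariants of C\u{a}ld\u{a}raru, Costello, and Tu.
\end{abstract}

\maketitle

\section{Introduction}

Kontsevich proposed that Gromov-Witten theory should be recoverable in every genus from the Fukaya category. The algebraic form of his prediction is that the Hochschild homology of a smooth proper Calabi-Yau category, with a splitting of the noncommutative Hodge filtration, carries a CohFT in the sense of \cite{km}; see \cite{ks,kkp}. Costello \cite{costello:tcft} and Kontsevich and Soibelman \cite{ks} constructed the operations indexed by smooth surfaces. These form a TCFT with \emph{positive boundary}: every surface must have an input. In \cite{costello:gp} Costello went around the problem of extending the operations to nodal curves by extracting numbers from a solution of the QME. C\u{a}ld\u{a}raru, Costello, and Tu \cite{cct,ct} carried this out for categories, and the resulting numbers are called categorical enumerative invariants (CEI). Their Morita invariance, their values for the ground field, and their holomorphic anomaly equations are treated in \cite{at,tu,st}. To our knowledge, it has remained open whether they come from a CohFT.

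The principle that trivializing the circle action produces the Deligne-Mumford spaces was established in genus zero in \cite{dc,kms} and for operads of all genera in \cite{ov}. Versions for modular operads appear in \cite{dsvv,tu}. The work closest to ours is that of Deshmukh \cite{deshmukh} on properads. His description of the full compactification uses annuli with two outputs as well as annuli with two inputs, and a theory with positive boundary has only the latter. His result for theories with positive boundary concerns a partial compactification. For smooth proper categories the missing operations are predicted by the cobordism hypothesis \cite{lurie}, which we do not use.

We prove that positive boundary already suffices for the full compactification, even if the pairing is degenerate (Theorem~\ref{extension}). For smooth proper categories this gives the predicted CohFT, including the unit axiom (Theorem~\ref{cohft}). We then show that its correlators are the CEI (Theorem~\ref{cei}). Thus the CEI obey the universal equations of Gromov-Witten theory that come from tautological relations.

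Our starting point is the idea of Harrelson, Voronov, and Z\'u\~niga \cite{hvz}, whose closed sector goes back to \cite{ksv,costello:gp}: the boundary of the real blowup of the moduli space consists of twist-attachments of smaller spaces of the same kind, so that the fundamental chains solve the QME. We use it twice. In Section~\ref{filling} it lets us fill in the twisting circles over one stable curve at a time. In Section~\ref{QME} it identifies the string vertex with the fundamental class. Positive boundary enters through the choice of inputs on the components of a nodal curve, and the new point is that these choices form a contractible space (Section~\ref{orientation}). Partially directed graphs already occur in the Feynman sums of \cite{ct}, and the description of acyclic orientations by height functions is classical \cite{gz}.

\subsection{Conventions on Chains and Properads}

We work over a field $\kk$ of characteristic zero and leave Koszul signs implicit. We write $C(X)$ for normalized singular chains, multiplied by the shuffle map. State spaces are $\Z/2$-graded complexes, and complexes of maps between them are regarded as $\Z$-graded and 2-periodic.

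A \emph{type} is a triple $c=(g,I,J)$ consisting of a genus, a \emph{nonempty} finite set $I$ of inputs, and a finite set $J$ of outputs. We also write $(g;k,l)$ if $|I|=k$ and $|J|=l$. The type is \emph{stable} if $2g-2+k+l>0$. A \emph{properad} $P$ consists of complexes or spaces $P(c)$, functorial in bijections, with a unit and associative compositions along connected directed graphs without directed cycles. Genera add as they do for surfaces. An example is $\End_V(g,I,J)=\Hom(V^{\otimes I},V^{\otimes J})$.

There are three unstable types: the annuli $(0;1,1)$ and $(0;2,0)$, and the disk $(0;1,0)$. The corresponding components of $P$ form a subproperad $U=(R,M,D)$, the \emph{unstable part} of $P$. Here $R$ is a dg algebra, $M$ is an $\Sg_2$-equivariant right $R\otimes R$-module, and $D$ is a right $R$-module. The other components form the \emph{stable part}.

All our structures are algebras over colored dg operads. By \cite{hinich}, such algebras form a model category whose weak equivalences are the quasi-isomorphisms and whose fibrations are the surjections. Moreover, a quasi-isomorphism of colored operads induces an equivalence of the homotopy categories of algebras.

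\section{The Framed Moduli Space}
\label{moduli}

Let $T$ be the circle group and $\MM_{g,n}$ the moduli space of stable curves. Its real blowup $\MU_{g,n}$ parameterizes stable curves with a ray, at each node, in the tensor product of the two tangent lines. We treat these as topological spaces and take their fundamental classes in the orbifold sense.

\emph{Twist-attaching} joins two marked points into a node and lets the ray at that node sweep out its circle. Summed over pairs of points on one curve, it gives an operator $\Delta$ on chains. Summed over pairs on two curves, it gives a bracket. The closed sector of \cite[Theorem 5.1]{hvz} states that the fundamental chains $S_{g,n}=[\MU_{g,n}/\Sg_n]$ satisfy
\begin{equation}
\label{master}
\partial S_{g,n}=-\Delta S_{g-1,n+2}-\frac12\sum_{\substack{g_1+g_2=g\\ n_1+n_2=n+2}}\{S_{g_1,n_1},S_{g_2,n_2}\}.
\end{equation}
We orient $T$ so that this holds with the complex orientations.

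For $n\ge1$, let $N_{g,n}\to\MU_{g,n}$ be the $T^n$-bundle of tangent rays at the marked points. An automorphism that preserves all the rays is the identity on a component with a marked point, hence on the adjacent components, and so on. Thus $N_{g,n}$ is a compact manifold with corners. It is a classifying space for the mapping class group of a surface with $n$ parameterized boundary circles.

Put $N(g,I,J)=N_{g,I\sqcup J}$. Composition attaches marked points and gives each new node the tensor product of the two rays. For both annuli we put $N=T$, and for the disk we take a point. Composition with an annulus rotates a ray. Composition with the disk forgets a marked point. If a sphere with only two special points $0,\infty$ remains, we contract it and multiply the two adjacent rays using $\partial_z\otimes\partial_{1/z}\mapsto1$. This is continuous, since plumbing parameters multiply.

The properad $N$ is weakly equivalent to Segal's properad of surfaces with at least one input. Indeed, both are aspherical, so we may pass to fundamental groupoids. A point of $N$ determines a surface by blowing up its special points and gluing along the rays. Triples consisting of a point of $N$, a Segal surface, and an isotopy class of identifications between them form a properad in groupoids, whose two projections are equivalences.

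The spaces $\MM(g,I,J)=\MM_{g,I\sqcup J}$ also form a properad, with a point for each unstable type. Forgetting all rays is a morphism
\[
\pi: N\to\MM .
\]
Let $\one=(\kk,\kk,\kk)$ be the unstable part of $C(\MM)$, and let $K$ be the unstable part of $H_\bullet(N)$. The properad $K$ is generated by an element $B$ of degree one and type $(0;1,1)$, a symmetric pairing $\mu$, and a trace $\epsilon$, with relations
\[
B^2=0,\qquad \mu\circ(B\otimes1)=\mu\circ(1\otimes B),\qquad \epsilon\circ B=0 .
\]
The standard loop in $T$ and the base points satisfy these relations as chains, so there is a standard morphism $K\to C(N)$. Its composite with $\pi$ factors through the augmentation $K\to\one$, $B\mapsto0$.

\section{Orientation of Graphs}
\label{orientation}

Let $c=(g,I,J)$ be a stable type and $\Gamma$ a connected stable graph of genus $g$ with legs $I\sqcup J$. A \emph{flag} is a leg or a half of an edge. An \emph{orientation} of $\Gamma$ is a set $o$ of flags, called inputs, such that
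\begin{enumerate}
\item every vertex has an input;
\item no leg in $J$ is an input;
\item no edge contains two inputs;
\item the edges containing an input, directed toward it, form no directed cycle.
\end{enumerate}
Each vertex then has a stable type. We call the edges without an input and the legs in $I\setminus o$ \emph{bent}. All other edges and legs are \emph{straight}. Let $O(\Gamma)$ be the set of orientations, ordered by inclusion.

\begin{prop}
\label{contractible}
The poset $O(\Gamma)$ is contractible.
\end{prop}

\begin{proof}
Call a vertex a root if it carries a leg from $I$. Let $\mathcal H$ be the space of real functions $f$ on the vertices such that every vertex other than a root has a neighbor with strictly smaller value. For $f\in\mathcal H$, let $o_f$ consist of $I$ and of the upper flag of each edge on which $f$ is not constant. This is an orientation.

For $o\in O(\Gamma)$, consider all functions that increase strictly along the directed edges of $o$. They form an open convex set, which is nonempty by (4). It lies in $\mathcal H$ by (1) and (2), and therefore equals $\{f\in\mathcal H\mid o_f\supset o\}$. So $f\mapsto o_f$ is continuous for the topology on $O(\Gamma)$ with basis the sets $\{o'\mid o'\supset o\}$, and each of these has contractible preimage. By McCord's theorems \cite{mccord}, $\mathcal H$ is weakly equivalent to the nerve of $O(\Gamma)$.

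The space $\mathcal H$ is closed under pointwise minima. Indeed, if $f(v)\le f'(v)$ and $f(w)<f(v)$, then $\min(f,f')$ is smaller at $w$ than at $v$. It also contains the line $\delta+\R$, where $\delta$ is the distance to the set of roots. The homotopy $\min(f,\delta+t)$, with $t$ running from $\max(f-\delta)$ down to $\min(f-\delta)$, retracts $\mathcal H$ onto this line.
\end{proof}

Given an unstable properad $U=(R,M,D)$ and a collection $X$ of complexes indexed by stable types, put
\[
\G_UX(c)=\bigoplus_{(\Gamma,o)}\Bigl(\bigotimes_{\text{straight}}R\otimes\bigotimes_{\text{bent}}M\otimes\bigotimes_{v}X(v)\Bigr)_{\Aut(\Gamma,o)} .
\]
The sum runs over the finitely many isomorphism classes of oriented graphs of type $c$.

Suppose we substitute oriented graphs for the vertices of $(\Gamma,o)$ and keep the inputs of the inner graphs. A flag of $\Gamma$ may cease to be an input, but it cannot become one. A directed cycle would lie in an inner graph or project to a directed closed walk in $\Gamma$. So the result is again an oriented graph. Among the labels that meet along an edge or leg, at most one lies in $M$, and we compose them in $U$. This makes $\G_U$ the monad of a colored operad, and quasi-isomorphic $U$ give quasi-isomorphic operads. We write $\G$ for $\G_{\one}$.

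The stable part of any properad under $U$ is a $\G_U$-algebra. For instance, a bent leg turns an output into an input by means of the pairing. The same definitions apply to spaces. We write $\G_T$ when $R=M=T$, and $\G$ when $R$ and $M$ are points.

\section{Filling in the Boundary}
\label{filling}

Consider the bar construction $Z_p=\G\,\G_T^{\,p}\,N$ on the stable part of $N$. Its face maps substitute one level of graphs into the next. The outermost face also forgets the circle labels, and the innermost one composes in $N$. Forgetting rays and attaching curves gives an augmentation $Z_\bullet\to\MM$.

\begin{thm}
\label{bar}
For every stable type $c$, the map $\Tot C(Z_\bullet(c))\to C(\MM(c))$ is a quasi-isomorphism.
\end{thm}

\begin{proof}
Each $Z_p(c)$ is a finite disjoint union of quotients of compact manifolds with corners by finite groups. Hence its singular and sheaf cohomology agree, and its map to $\MM(c)$ is proper. By proper base change for simplicial spaces \cite[\S5.3]{deligne}, it suffices to show that the simplicial fiber over every point has the rational cohomology of a point.

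Fix a stable curve $\Sigma$ with set of nodes $E$. For $F\subset E$, let $\Gamma_F$ be the dual graph with all edges outside $F$ contracted. Its vertices are the connected components of the normalization $\Sigma_F$ of $\Sigma$ at $F$. Let $\mathcal P$ be the poset of pairs $(F,o)$ with $o\in O(\Gamma_F)$, in which there is an arrow $(F,o)\to(F',o')$ if $F\subset F'$ and every flag of $\Gamma_F$ lying in $o'$ lies in $o$.

Such an arrow says precisely that $(\Gamma_{F'},o')$ is obtained by substituting oriented graphs for the vertices of $(\Gamma_F,o)$. In particular, if $\Gamma_v$ is the dual graph of the component $v$ of $\Sigma_F$, with the type given by $o$, then
\begin{equation}
\label{comma}
\{o'\in O(\Gamma_E)\mid (F,o)\to(E,o')\}\cong\prod_{v}O(\Gamma_v).
\end{equation}

A lift of $\Sigma_F$ to $\prod_vN(v)$ consists of a point $r$ of the torus $T_F$ of rays at the nodes outside $F$, and a collection $\tau$ of tangent rays at the flags of $\Gamma_F$. Let $\mathcal F$ be the topological category with objects $(F,o,r,\tau)$ that has a single arrow to $(F',o',r',\tau')$ whenever $(F,o)\to(F',o')$ and $r'$ is the restriction of $r$. No condition is placed on $\tau$ and $\tau'$.

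We claim that the fiber of $Z_\bullet(c)$ over $\Sigma$ is the quotient of the nerve of $\mathcal F$ by $\Aut\Sigma$. A point of $Z_p(c)$, with an identification of its curve with $\Sigma$, gives a chain $(F_0,o_0)\to\dots\to(F_p,o_p)$, a lift $(r_p,\tau_p)$ of $\Sigma_{F_p}$, and circle labels. For $1\le i\le p$ there is one label for each flag of $\Gamma_{F_{i-1}}$ and one for each node in $F_i\setminus F_{i-1}$. Composing from the inside out, we obtain lifts $(r_i,\tau_i)$ for all $i$. The label of a flag is the angle from $\tau_i$ to $\tau_{i-1}$. The label of a node is the angle from the product of its two rays in $\tau_i$ to its ray in $r_{i-1}$. Thus the lifts determine the labels, and the only constraint on them is that $r_{i-1}$ restricts to $r_i$. The $i$th face map omits the $i$th lift. This proves the claim.

Since $\Aut\Sigma$ is finite, it remains to show that the nerve of $\mathcal F$ is contractible. Forgetting $\tau$ is an equivalence of topological categories, with an inverse given by fixed reference rays. The nerve of the resulting category is the homotopy colimit of the diagram $(F,o)\mapsto T_F$ over $\mathcal P$. By \eqref{comma} and Proposition~\ref{contractible}, the subposet on which $F=E$ is homotopy cofinal, so we may restrict the diagram to it \cite[\S19.6]{hirschhorn}. There the diagram is constant with value a point. Its homotopy colimit is the nerve of $O(\Gamma_E)$, which is contractible by Proposition~\ref{contractible}.
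\end{proof}

\section{TCFTs and Splittings}
\label{TCFT}

\begin{df}
A \emph{TCFT with positive boundary} is a morphism $\rho:P\to\End_V$, where $(V,b)$ is a complex and $P$ is a properad equipped with an isomorphism to $C(N)$ in the homotopy category. We assume given a morphism $K\to P$ that agrees with the standard one on homology.
\end{df}

In particular, $V$ is a representation of $K$, with operations $B$, $\mu$, and $\epsilon$. Its homology $H$ inherits a pairing, denoted $\eta$, and a trace. We regard $H$ as a representation of $K$ with $b=B=0$.

\begin{df}
A \emph{splitting} is an even section
\[
s:H\to H_\bullet(V[[u]],b+uB)
\]
of the projection $u\mapsto0$ such that $\mu(s(x)(u),s(y)(-u))=\eta(x,y)$. It is \emph{unital} if in addition $\epsilon(s(x))=\epsilon(x)$ in $\kk[[u]]$.
\end{df}

Categories enter through the following theorem of Costello and Kontsevich-Soibelman \cite{costello:tcft,ks}, which we take in the combinatorial form of \cite{ww,egas,cct}. Let $A$ be a finite-dimensional unital cyclic $A_\infty$ algebra of dimension $d$, graded by $\Z$ or $\Z/2$. Then the normalized Hochschild complex of $A$, shifted by $d$, is a TCFT with positive boundary. Here $P$ is the properad of black-and-white ribbon graphs, $B$ is the Connes operator, $\mu$ is the Mukai pairing, and $\epsilon$ is the Calabi-Yau trace. Proper Calabi-Yau categories with a generator have such models \cite{ks,at}.

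If $A$ is smooth, then $H$ is finite-dimensional and $\eta$ is nondegenerate \cite{shklyarov}. If $A$ is also $\Z$-graded, then splittings exist. Indeed, a section $s_0$ exists by Kaledin's degeneration theorem \cite{kaledin}, and if $G=1+O(u)$ is its Gram operator, then $s_0G^{-1/2}$ is a splitting. A graded splitting is unital for degree reasons when $HH_j(A)=0$ for $j<-d$, as for a Calabi-Yau $d$-fold.

From now on we fix a TCFT and a splitting. \emph{If the splitting is not unital, we delete the disk from all properads and $\epsilon$ from all representations.}

The free properad on $B,\mu,\epsilon$ maps to $K$ bijectively in degree zero and surjectively in degree one. Adjoining generators of degree at least two, we obtain a cofibrant resolution $K'\to K$, concentrated in unstable types.

\begin{prop}
\label{transfer}
There is a zigzag of quasi-isomorphisms of $K$-representations from $V$ to $H$ which is the identity on homology and carries $s$ to the constant splitting. It induces an isomorphism $\End_V\cong\End_H$ in the homotopy category of properads under $K$. Moreover, there are morphisms of properads under $K'$
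\[
P\xleftarrow{\ \sim\ }Q\xrightarrow{\ \sim\ }C(N),\qquad \rho_H:Q\to\End_H,
\]
such that $\rho_H$ corresponds to $\rho$ under this isomorphism.
\end{prop}

\begin{proof}
Represent $s$ by $\sum s_iu^i$, where $s_i:H\to V$ and $bs_i+Bs_{i-1}=0$. Let $L$ be the free resolution of $\kk$ over the exterior algebra $\kk[B]$, with even basis $v_0,v_1,\dots$ and $bv_i=-Bv_{i-1}$. Put $W=L\otimes H$. We have $\kk[B]$-linear quasi-isomorphisms $p:W\to V$, $v_i\otimes x\mapsto s_ix$, and $q:W\to H$, the augmentation.

A symmetric pairing on $W$ for which $B$ is self-adjoint is a cocycle on the complex $\Sq W=(W\otimes_{\kk[B]}W)_{\Sg_2}$. The homology of $\Sq W$ is spanned by the cycles
\[
\sum_{i+j=m}(-1)^j(v_i\otimes x)\otimes(v_j\otimes y).
\]
The definition of a splitting says that $p^*\mu$ and $q^*\eta$ agree on them, so these two cocycles are cohomologous.

Let $W'$ be the tensor product of $W$ with the cellular chains of an interval. The two ends embed $\Sq W\oplus\Sq W$ in $\Sq W'$. The class of $(p^*\mu,q^*\eta)$ extends to $\Sq W'$, hence so does the cocycle itself. In the unital case $p^*\epsilon=q^*\epsilon$, and we pull this trace back to $W'$. We obtain the zigzag
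\[
V\xleftarrow{p}(W,p^*\mu)\to W'\leftarrow(W,q^*\eta)\xrightarrow{q}H .
\]
The section $x\mapsto\sum(v_i\otimes x)u^i$ maps to $s$ on the left and to the constant splitting on the right.

Factor $p$ as an injective quasi-isomorphism followed by a surjective one, giving the middle term the pairing and trace pulled back from $V$. Now every arrow $f:V_1\to V_2$ of the zigzag is injective or surjective. As in \cite{fresse}, consider the properad
\[
\End_f(g,I,J)=\{(\phi_1,\phi_2)\mid f^{\otimes J}\phi_1=\phi_2f^{\otimes I}\}.
\]
It is a fiber product of two quasi-isomorphisms, one of which is surjective. So both projections $\End_f\to\End_{V_i}$ are quasi-isomorphisms, and they are morphisms under $K$. This proves the second assertion.

Finally, factor $K'\to P$ as a cofibration $K'\to Q$ followed by a quasi-isomorphism. Then $Q$ is cofibrant, so the given equivalence is represented by a morphism $Q\to C(N)$. Its restriction to $K'$ is homotopic to the standard morphism. Indeed, the obstruction to extending a homotopy over a generator of degree $m$ lies in $H_m$ of a circle or a point. It vanishes for $B,\mu,\epsilon$ by assumption, and for the other generators because $m\ge2$. By homotopy extension we may take $Q\to C(N)$ to be a morphism under $K'$. The morphism $\rho_H$ exists because $Q$ is cofibrant under $K'$.
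\end{proof}

\section{The Cohomological Field Theory}

\subsection{Extension to stable curves}

Let $U=(R,M,D)$ and $X$ be the unstable and stable parts of $Q$. The map $K'\to U$ is a quasi-isomorphism. By adjoining generators, factor $K'\to\one$ through a quasi-isomorphism $\bar K\to\one$, and form the pushout
\[
\bar U=(\bar R,\bar M,\bar D)=U\sqcup_{K'}\bar K .
\]
Then $\bar K\to\bar U$ is a quasi-isomorphism as well. Indeed, adjoining a generator $x$ to $R$ replaces $R$ by $R\langle x\rangle$ and $M,D$ by the induced modules, while adjoining one to $M$ or $D$ adds a free module. Filter by the number of occurrences of the new generator. The graded pieces are sums of tensor products over $\kk$ of copies of $R,M,D$, so each step preserves quasi-isomorphisms.

Let $Y$ be either $C(\MM)$ or $\End_H$. It receives morphisms from $Q$ and from $\one$ that agree on $K'$, and hence a morphism from $\bar U$. In the first case this gives a quasi-isomorphism $\bar U\to\one$. Put
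\[
\bar X=\Tot\bigl(\G_{\bar U}\,\G_U^{\,\bullet}X\bigr),
\]
using normalized complexes and direct sums. This is a $\G_{\bar U}$-algebra through the shuffle map. Composing all labels in $Y$ gives a morphism $\ev_Y:\bar X\to Y$ of $\G_{\bar U}$-algebras.

We identify the homotopy categories of $\G_{K'}$- and $\G_K$-algebras, and likewise those of $\G_{\bar K}$- and $\G$-algebras. In the former, $\rho_H$ defines a morphism $C(N)\to\End_H$.

\begin{thm}
\label{extension}
There is a morphism $\Phi:C(\MM)\to\End_H$ in the homotopy category of $\G$-algebras such that $\Phi\circ\pi=\rho_H$ in the homotopy category of $\G_K$-algebras. If $s$ is unital, $c=(g,I,J)$ is stable, and $f:\MM(g,I,J\sqcup *)\to\MM(c)$ forgets the point $*$, then
\begin{equation}
\label{cap}
\Phi(f_*a)=\epsilon\circ_*\Phi(a)
\end{equation}
for every homology class $a$.
\end{thm}

\begin{proof}
The quasi-isomorphisms $Q\to C(N)$ and $\bar U\to\one$, with the shuffle map, give a simplicial morphism $\G_{\bar U}\G_U^{\,\bullet}X\to C(Z_\bullet)$. It is a quasi-isomorphism in each simplicial degree, by the K\"unneth formula and exactness of coinvariants. By Theorem~\ref{bar}, $\ev_{C(\MM)}$ is therefore a quasi-isomorphism. Set
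\[
\Phi=\ev_{\End_H}\circ\ev_{C(\MM)}^{-1}.
\]
The bar resolution $\Tot(\G_U^{\,\bullet+1}X)\to X$ is a quasi-isomorphism, and its source maps to $\bar X$ compatibly with both evaluations. Hence $\Phi\circ\pi=\rho_H$.

For \eqref{cap}, write $c^*=(g,I,J\sqcup*)$. In $\bar X(c^*)$ the leg $*$ of the outermost graph is straight, so it has a label in $\bar R$. Let $\bar X^D(c)$ and $\bar X^{\bar D}(c)$ be obtained by replacing this tensor factor with the right $R$-module $D$ or $\bar D$. Both evaluate to $Y(c)$. We will construct the last arrow of a diagram
\begin{equation}
\label{zig}
\bar X(c^*)\xrightarrow{\ \epsilon\circ\ }\bar X^{\bar D}(c)\xleftarrow{\ \sim\ }\bar X^D(c)\xrightarrow{\ \kappa\ }\bar X(c),
\end{equation}
whose middle arrow comes from the quasi-isomorphism $D\to\bar D$.

By a \emph{capping} of a stable collection $X'$ we mean equivariant chain maps $D\otimes X'(e^*)\to X'(e)$ for all types $e$ with $e^*$ stable. When $e$ is an annulus, the target is understood to be $R$ or $M$. Composition in $Q$ gives a capping of $X$.

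A capping of $X'$ induces one of $\G_UX'$. Compose the element of $D$ with the label of the leg $*$, and cap the vertex carrying that leg. If this vertex becomes an annulus, erase it and compose its element of $U$ with the two adjacent labels. Since the edge or leg at an input is straight, at most one of these three factors lies in $M$. The remaining vertices keep their inputs and no directed cycle is created, so we get an oriented graph. If no vertex remains, we get an element of $R$ or $M$.

By associativity of composition, the unit and multiplication of $\G_U$ and the map $\G_UX\to X$ commute with these cappings. Applying the same rule to the outermost graph, through $U\to\bar U$, thus defines a simplicial map. Its totalization is $\kappa$.

Since $Y$ is a properad, $\kappa$ commutes with $\ev_Y$. So \eqref{zig} gives a map $H_\bullet\bar X(c^*)\to H_\bullet\bar X(c)$ which $\ev_Y$ carries to composition with the disk. This composition is $f_*$ for $Y=C(\MM)$ and $\epsilon\circ_*$ for $Y=\End_H$.
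\end{proof}

\begin{rem}
The construction of $\Phi$ uses the chain-level choices made in Proposition~\ref{transfer}, and we do not claim that the classes below are independent of them. Their correlators are, by Theorem~\ref{cei}.
\end{rem}

\subsection{The axioms}

Suppose that $H$ is finite-dimensional and $\eta$ is nondegenerate. A \emph{CohFT} is a family of even $\Sg_n$-equivariant maps $\Omega_{g,n}:H^{\otimes n}\to H^\bullet(\MM_{g,n})$ whose pullbacks under the attaching maps are obtained by contraction with $\eta^{-1}$. A \emph{flat unit} is a vector $1\in H$ such that
\[
\Omega_{0,3}(x,y,1)=\eta(x,y),\qquad \Omega_{g,n+1}(x_1,\dots,x_n,1)=f^*\Omega_{g,n}(x_1,\dots,x_n).
\]
For $n\ge1$, define $\Omega_{g,n}$ as the transpose of the map induced by $\Phi$ on homology in type $(g;n,0)$. Define $1\in H$ by $\eta(1,x)=\epsilon(x)$.

\begin{thm}
\label{cohft}
The classes $\Omega_{g,n}$, $n\ge1$, satisfy the axioms of a CohFT, and their pullbacks to $N_{g,n}$ are the operations of the TCFT. If $s$ is unital, they extend uniquely to a CohFT for all stable $(g,n)$ with flat unit $1$. This applies in particular to the shifted Hochschild homology of every smooth, finite-dimensional, unital cyclic $A_\infty$ algebra with a splitting.
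\end{thm}

\begin{proof}
On homology $\Phi$ is a morphism of $\G$-algebras with $\Phi\circ\pi_*=\rho_*$. This gives equivariance and the assertion about pullbacks. Compatibility with bent legs says that $\Phi$ in type $(g,I,J)$ is obtained from $\Omega_{g,I\sqcup J}$ by raising the indices in $J$ with $\eta^{-1}$.

Consider a stable graph with one edge and $n\ge1$ legs, and make all legs inputs. If the edge separates, direct it away from a vertex that has a leg. If it is a loop, leave it bent. In both cases we have an orientation, and compatibility of $\Phi$ with this oriented graph is the attaching axiom.

Now let $s$ be unital. The first unit axiom holds because capping a pair of pants gives an annulus. The second, for $n\ge1$, is \eqref{cap}.

It remains to treat $n=0$ and $g\ge2$. Put $\alpha=\Omega_{g,1}(1)$, and let $p_1,p_2:\MM_{g,2}\to\MM_{g,1}$ be the forgetful maps. Then $p_1^*\alpha=\Omega_{g,2}(1,1)=p_2^*\alpha$. We have $p_{1*}p_2^*=f^*f_*$, because $\MM_{g,2}$ maps birationally to the fiber square of $f:\MM_{g,1}\to\MM_g$. With $\psi$ the cotangent class, it follows that
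\[
(2g-2)\alpha=p_{1*}(p_1^*\alpha\cdot p_2^*\psi)=p_{1*}p_2^*(\alpha\psi)=f^*f_*(\alpha\psi).
\]
Pullback under a forgetful map is injective. So there is a unique class $\Omega_{g,0}$ with $f^*\Omega_{g,0}=\alpha$. Its attaching axioms may be checked after adding a marked point to one vertex, where they become the axioms for $\Omega_{g,1}(1)$.
\end{proof}

\section{Quantum Master Equation and Correlators}
\label{QME}

We keep the assumptions on $H$ and $\eta$. Disks play no role in this section. We first recall the definition of CEI from \cite{costello:gp,cct,ct}, omitting the formal variables that record genus and Euler characteristic.

For a $\G_K$-algebra $Y$, give $Y(g;k,l)[u_1^{-1},\dots,u_{k+l}^{-1}]$ the equivariant differential $\partial+\sum u_iB_i$. Take coinvariants under $\Sg_k\times\Sg_l$, with $\Sg_k$ twisted by the sign. The product of these complexes over stable types, suitably shifted, is a complete dg Lie algebra $\gh(Y)$. Its differential has two further terms: $\iota$ bends an output into an input, and $\Delta$ joins two outputs through $\mu\circ(B\otimes1)$. Its bracket joins outputs of one element to inputs of another through $B$.

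The construction is functorial, and it sends quasi-isomorphisms to filtered quasi-isomorphisms. Hence gauge classes of Maurer-Cartan elements of $\gh(Y)$ form a functor on the homotopy category of $\G_K$-algebras. We use the following facts from the cited papers.

\begin{enumerate}
\item[(a)] Up to gauge, $\gh(P)$ has a unique Maurer-Cartan element $\widehat\V$ whose component of type $(0;1,2)$ is one half of a pair of pants.

\item[(b)] Twist-attaching makes
\[
\mathfrak g=\prod_{g,\,n\ge1}C(N_{g,n})[u_1^{-1},\dots,u_n^{-1}]_{\Sg_n},\qquad
\mathfrak h(V)=\prod_{g,\,n\ge1}\Sym^n(V[u^{-1}])
\]
into dg Lie algebras, after shifts, whose Maurer-Cartan equation is the QME. Turning one point into an input gives filtered quasi-isomorphisms $\iota:\mathfrak g\to\gh(C(N))$ and $\iota:\mathfrak h(V)\to\gh(\End_V)$. Thus $\widehat\V$ corresponds to a solution $\V\in\mathfrak g$, the \emph{string vertex}. Here $\V_{g,n}$ has degree $6g-6+2n$, and $\V_{0,3}$ is a point with coefficient $1/3!$. Likewise $\rho(\widehat\V)$ corresponds to a solution $\beta_V\in\mathfrak h(V)$.

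\item[(c)] The exponential of $\beta_V$ defines a line in the homology of the Fock complex of $V((u))$. The splitting polarizes $H_\bullet(V((u)),b+uB)$ and identifies this line with the span of the exponential of an element $F\in\mathfrak h(H)$, the \emph{CEI potential}. The passage from $\beta_V$ to $F$ is natural in quasi-isomorphisms of $K$-representations that preserve the splitting. If $b=B=0$ and the splitting is constant, then $F=\beta_V$.
\end{enumerate}

Let $\overline N_{g,n}\to\MM_{g,n}$ be the $T^n$-bundle of tangent rays at the marked points. Its equivariant homology is $H_\bullet(\MM_{g,n})$, the isomorphism being given by taking the constant term in the variables $u_i^{-1}$ and projecting. One of the operators $\pm u_i$ acts on it as cap product with the cotangent class, and we denote this operator by $\psi_i$ as well. Regarding $F_{g,n}$ as a symmetric tensor, define
\[
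\langle\tau_{k_1}(x_1)\cdots\tau_{k_n}(x_n)\rangle_g
\]
as $n!$ times the pairing of $x_1\otimes\dots\otimes x_n$ with the constant term of $\psi_1^{k_1}\cdots\psi_n^{k_n}F_{g,n}$. These are the CEI. Other conventions for $u$ or for the orientation of $T$ change them by universal signs.

After the rays at the nodes are forgotten, a twist-attached chain is constant along its circle, so it vanishes in normalized chains. By the QME, the image of $\V_{g,n}$ in the equivariant chains of $\overline N_{g,n}$ is therefore a cycle. We identify it by a degree argument of the kind used in \cite{costello:gp,cz,tu}.

\begin{prop}
\label{degree}
This cycle represents $[\MM_{g,n}]/n!$.
\end{prop}

\begin{proof}
Project the constant term of $\V_{g,n}$ to $\MU_{g,n}/\Sg_n$. Twist-attached chains lie on the boundary, so we obtain a relative cycle of top dimension. We show by induction on dimension that its class is that of $S_{g,n}$. This holds for $(g,n)=(0,3)$.

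Twist-attaching takes relative cycles to cycles of $\partial\MU_{g,n}/\Sg_n$ modulo the locus with at least two nodes, and the resulting classes depend only on the given relative classes. Both $\V$ and $S$ satisfy \eqref{master}. By the induction hypothesis, $\partial\V_{g,n}$ and $\partial S_{g,n}$ thus have the same multiplicity along each open boundary face. Since $\MU_{g,n}$ is connected and has nonempty boundary, a relative class of top dimension is determined by these multiplicities. This completes the induction.

The map $\MU_{g,n}\to\MM_{g,n}$ is an isomorphism over the smooth curves, so the image of $\V_{g,n}$ has the asserted degree.
\end{proof}

\begin{thm}
\label{cei}
For all stable $(g,n)$ with $n\ge1$,
\[
\langle\tau_{k_1}(x_1)\cdots\tau_{k_n}(x_n)\rangle_g
=\int_{\MM_{g,n}}\Omega_{g,n}(x_1,\dots,x_n)\,\psi_1^{k_1}\cdots\psi_n^{k_n}.
\]
\end{thm}

\begin{proof}
Let $f:V_1\to V_2$ be an arrow of the zigzag in Proposition~\ref{transfer}. Since $f$ preserves the pairing, $y\mapsto(\iota y,\iota f_*y)$ maps $\mathfrak h(V_1)$ to $\gh(\End_f)$. So transporting $\beta_V$ along the zigzag corresponds, under $\iota$, to transporting $\rho(\widehat\V)$ along $\End_V\cong\End_H$. By (c), the transported element of $\mathfrak h(H)$ is $F$. By (a), (b), and Theorem~\ref{extension}, we obtain an equality of gauge classes
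\[
\iota F=\rho_H(\iota\V)=\Phi(\iota\,\pi\V).
\]

For a $\G$-algebra $Y$ we have $B=0$, so $\Delta$ and the bracket of $\gh(Y)$ vanish. Also $\iota$ raises the number of inputs. The components with one input of a Maurer-Cartan element are therefore $\partial$-cycles. Their homology classes are gauge invariant and natural in the homotopy category of $\G$-algebras. Since $\Phi$ commutes with bending, it follows that
\[
\eta^{\otimes n}(F_{g,n},x_1\otimes\dots\otimes x_n)=\Phi([\pi\V_{g,n}])(x_1,\dots,x_n).
\]
Here $[\pi\V_{g,n}]$ is viewed as a symmetric element of $H_\bullet(\MM_{g,n})[u_1^{-1},\dots,u_n^{-1}]$, and $\Phi$ is applied coefficientwise in type $(g;n,0)$.

The map $\pi$ factors through $\overline N_{g,n}$ and commutes with the operators $u_i$. By Proposition~\ref{degree}, the constant term of $\psi_1^{k_1}\cdots\psi_n^{k_n}[\pi\V_{g,n}]$ is
\[
\frac1{n!}\,\psi_1^{k_1}\cdots\psi_n^{k_n}\cap[\MM_{g,n}].
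\]
The theorem now follows from the definition of $\Omega_{g,n}$.
\end{proof}

\begin{rem}
Every linear relation in $H^\bullet(\MM_{g,n})$, $n\ge1$, among boundary strata decorated with cotangent classes thus gives an equation for the CEI of every smooth proper Calabi-Yau category with a splitting. No semisimplicity is needed. Examples are the WDVV equation, the topological recursion relations, and Getzler's relation in genus one. For a unital splitting, the flat unit also gives the string and dilaton equations.
\end{rem}

\end{document}
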